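\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\rd}{\,\mathrm{d}}
\newcommand{\bs}{\backslash}
\newcommand{\half}{\tfrac12}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\len}{length}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Sel}{Sel}

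\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Twisted adjoint $L$-functions at the central point]{Twisted adjoint $L$-functions at the central point: non-vanishing and holomorphy in every rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\mu$ be a conjugate symplectic Hecke character of a CM field. We study $L(s,\Pi,\Ad\otimes\mu)$ at $s=\half$ for regular algebraic conjugate self-dual cuspidal representations $\Pi$ of $\GL_n$, with $n$ arbitrary. If $L(\half,\mu)\neq0$, the central value is nonzero for infinitely many $\Pi$ of any given sufficiently regular weight. When $\mu$ comes from an elliptic curve, every weight occurs, at one fixed level. If instead $\mu$ comes from an elliptic curve over $\Q$ of analytic rank one, then $L(s,\Pi,\Ad\otimes\mu)$ has no pole at $s=\half$ for any $\Pi$ whose conductor is prime to that of the curve.
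\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns two questions about twisted adjoint $L$-functions of $\GL_n$ at the centre of the critical strip: whether they are holomorphic there, and whether they can be nonzero there. We treat both, for all $n$, through Fourier--Jacobi periods on definite unitary groups.

\subsection{What is known about adjoint $L$-functions?}

Let $\Pi$ be a cuspidal automorphic representation of $\GL_n$ over a number field, and $\mu$ a unitary Hecke character. Put
\[
L(s,\Pi,\Ad\otimes\mu)=\frac{L(s,\Pi\times\Pi^\vee\otimes\mu)}{L(s,\mu)}.
\]
Functoriality predicts that this function has no pole in $0<\mathrm{Re}\,s<1$, so that every zero of the denominator is a zero of the numerator. This is a theorem of Gelbart and Jacquet~\cite{GJ} for $n=2$, and of L.~Yang~\cite{YL2} for $n\le4$; see also~\cite{HZ}. To our knowledge it is open for $n\ge5$. It implies the twisted Dedekind conjecture in degree $n$, cf.~\cite[Theorem~B]{YL1}.

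Non-vanishing at $s=\half$ has been studied for $n=2$, for instance by Sugiyama and Tsuzuki~\cite{ST1,ST2}. For general $n$ the closest result we know is~\cite[Theorem~C]{YL1}. It assumes that the Dedekind zeta function of some extension of degree $n$ is nonzero at $\half$, and produces one cuspidal $\Pi$ with $L(\half,\Pi\times\Pi^\vee)\ne0$. It does not prescribe the Archimedean components of $\Pi$. These works integrate the kernel of the trace formula against a mirabolic Eisenstein series (a Maass form in~\cite{ST2}), following Jacquet--Zagier~\cite{JZ} and Flicker~\cite{Fli}.

\subsection{What is proved here?}

Let $E$ be a CM field with maximal totally real subfield $F$, and let $\mu$ be a conjugate symplectic Hecke character of $E$. Its Archimedean components have the form $(z/|z|)^{2k_v+1}$ with $k_v\ge0$. The character of a CM elliptic curve over $F$ is of this kind, with all $k_v=0$. Let $n\ge2$, and let $\cA(\lambda)$ be the set of regular algebraic conjugate self-dual cuspidal representations of $\GL_n(\bA_E)$ of weight $\lambda$. There are two main results.

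\begin{itemize}
\item \emph{Non-vanishing} (Theorem~\ref{thm:nonvanishing}). Assume that $L(\half,\mu)\ne0$. For every weight with $\lambda_{v,i}-\lambda_{v,i+1}\ge k_v$ there are infinitely many $\Pi\in\cA(\lambda)$, even up to twist, such that
\[
L(\half,\Pi,\Ad\otimes\mu)\neq0.
\]
They can be chosen so that their Galois representations are irreducible and not induced. If all $k_v=0$, there is no condition on $\lambda$, and a single level carries such a $\Pi$ in every weight.

\item \emph{Holomorphy} (Theorem~\ref{thm:vanishing} and Corollary~\ref{coro:holomorphy}). Let $\mu$ be the character of a CM elliptic curve $A$ over $\Q$, and assume that $L(\half,\mu)=0$. Then
\[
L(\half,\Pi\times\Pi^\vee\otimes\mu)=0
\]
for every $\lambda$ and every $\Pi\in\cA(\lambda)$ that is unramified or square integrable at each non-split bad prime of $A$. So if $A$ has analytic rank at most one, $L(s,\Pi,\Ad\otimes\mu)$ is holomorphic at $s=\half$.
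\end{itemize}
The second result concerns only the central point, and only vanishing to first order. We do not prove the holomorphy conjecture in general.

Both results come from one identity. Let $G$ be a definite unitary group of rank $n$, let $k_f$ be the automorphic kernel of a test function $f$, and let $\theta_\phi$ be a theta function in the Weil representation of $G$. We expand
\[
J(f,\phi)=\int_{[G]}k_f(x,x)\theta_\phi(x)\rd x
\]
in two ways. This is the construction of~\cite{JZ} with the Eisenstein series replaced by a theta function. The analogy between these two functions underlies Liu's relative trace formulae~\cite{Liu}. The spectral terms are Fourier--Jacobi periods of $\pi\otimes\overline\pi$, and by the theorem of Boisseau, Lu and Xue~\cite{BLX2,BLX3} they detect $L(\half,\Pi\times\Pi^\vee\otimes\mu)$. The geometric terms are toric periods of $\theta_\phi$, which detect central Hecke $L$-values, cf.~\cite{YT,BFG}.

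Since $G$ is definite, its tori come from \emph{totally real} extensions of $F$. Over such fields the known cases of the Birch and Swinnerton-Dyer conjecture are available, and they give the second result. For the first result we use the torus $\U(1)^n$, whose period involves only $L(\half,\mu)$. Thus no hypothesis on fields of degree $n$ is needed. To make $\Pi$ cuspidal we take $f$ supercuspidal at a split place. The ordinary orbital integrals of $f$ then vanish on this torus. The point is that the orbital integrals twisted by the Weil representation do not, and we prove this by computing them modulo $q-1$.

\subsection{Notation and conventions}

\begin{itemize}
\item $F$ is a totally real field and $E/F$ is a totally imaginary quadratic extension, with conjugation $\mathsf c$ and quadratic character $\eta$. Their adele rings are $\bA$ and $\bA_E$. We fix a nontrivial character $\psi$ of $F\bs\bA$, and $\tau\in E^\times$ with $\tau^{\mathsf c}=-\tau$. The group of elements of norm one is $E^1$. For a group $H$ over $F$ we put $[H]=H(F)\bs H(\bA)$.

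\item $\mu$ is a character of $E^\times\bs\bA_E^\times$ with $\mu|_{\bA^\times}=\eta$. For each real place $v$ of $F$ we identify $E_v$ with $\C$ by the embedding $\sigma_v$ for which $\mu_v(z)=(z/|z|)^{2k_v+1}$ with $k_v\ge0$.

\item A weight is a family $\lambda=(\lambda_v)_{v\mid\infty}$ of sequences of integers $\lambda_{v,1}\ge\dots\ge\lambda_{v,n}$. The set $\cA(\lambda)$ consists of the cuspidal representations $\Pi$ of $\GL_n(\bA_E)$ such that $\Pi^{\mathsf c}\simeq\Pi^\vee$ and such that $\Pi_v$ has parameter $\bigoplus_i(z/\bar z)^{\lambda_{v,i}+(n+1)/2-i}$ for all $v\mid\infty$.

\item A skew-Hermitian space $V$ over $E$ is called definite if $\U(V)(F_v)$ is compact for all $v\mid\infty$.

\item Automorphic $L$-functions are completed and have centre $\half$. The $L$-function $L(A/F,s)$ of an elliptic curve has centre $1$.

\item We fix a prime $p$ and an isomorphism $\overline\Q_p\simeq\C$.
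\end{itemize}

\part{A trace formula with a theta function}

\section{Recollections}

\subsection{Weil representations}

Let $V$ be a skew-Hermitian space of dimension $n$, and $G=\U(V)$. The pair $(\psi,\mu)$ determines a Weil representation $\omega=\bigotimes_v\omega_v$ of $G(\bA)$, and theta functions $\theta_\phi$ on $[G]$ for $\phi\in\omega$, cf.~\cite{GGP}. If $V$ is definite we use only the $G(F_\infty)$-finite vectors, which are dense. We need the following standard facts.

\begin{itemize}
\item Let $v$ be a finite place split in $E$. A place $w\mid v$ identifies $G(F_v)$ with $\GL_n(E_w)$. Then $\omega_v$ is realized on Schwartz functions on row vectors by
\begin{equation}\label{eq:split_model}
\omega_v(g)\Phi(u)=\mu_w(\det g)\,|\det g|^{1/2}\,\Phi(ug),\qquad\Phi\in\cS(E_w^n),
\end{equation}
cf.~\cite[Section~8.1]{BLX2}.

\item Let $v$ be real. There are two definite spaces of dimension $n$ over $E_v$. By the Fock model, their Weil representations are
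\begin{equation}\label{eq:fock}
\bigoplus_{m\ge0}\Sym^m(\C^n)\otimes{\det}^{k_v+1}
\qquad\text{and}\qquad
\bigoplus_{m\ge0}\Sym^m(\C^n)^\vee\otimes{\det}^{k_v}.
\end{equation}

\item The complex conjugate of $\omega_v$ is the Weil representation for $(\psi_v^{-1},\mu_v^{-1})$. Rescaling $\psi_v$ by a norm from $E_v^\times$ does not change the isomorphism class of $\omega_v$.
\end{itemize}

\subsection{Base change}\label{subsec:BC}

We use the endoscopic classification for unitary groups~\cite{Mok,KMSW}, including the local Langlands correspondence in the form described in~\cite{GGP}. The global facts we need are these.

\begin{itemize}
\item Let $\pi$ be a cuspidal representation of $G(\bA)$ whose weak base change $\Pi$ is cuspidal. Then $\pi$ has multiplicity one, and $\pi_v$ lies in the $L$-packet attached to $\Pi_v$ for every $v$~\cite{Mok,KMSW}.

\item Let $V$ be definite. Suppose that $\pi_v$ has highest weight $\lambda_v$ for all $v\mid\infty$, and is supercuspidal at some split place. Then the base change of $\pi$ lies in $\cA(\lambda)$~\cite{Lab,Shi}.

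\item Every $\Pi\in\cA(\lambda)$ is tempered. It has an $n$-dimensional $p$-adic Galois representation $r_\Pi$, which is compatible with the local Langlands correspondence at all finite places not above $p$~\cite{CH,Car}.
\end{itemize}

\subsection{Fourier--Jacobi periods}

The next theorem is the equal rank case of~\cite[Theorem~1.1]{BLX3}, with $(\psi,\mu)$ replaced by their inverses. The case $n=1$ goes back to Rogawski~\cite{Rog} and T.~Yang~\cite{YT}.

\begin{theorem}\label{thm:GGP}
Let $n\ge1$, $\Pi_1\in\cA(\lambda)$ and $\Pi_2\in\cA(\lambda')$. The following are equivalent.
\begin{enumerate}
\item $L(\half,\Pi_1\times\Pi_2\otimes\mu)\ne0$.
\item There are a skew-Hermitian space $V$ of dimension $n$, cuspidal representations $\pi_1,\pi_2$ of $\U(V)(\bA)$ with weak base changes $\Pi_1,\Pi_2$, and vectors $\varphi_i\in\pi_i$, $\phi\in\omega$, such that
\[
\int_{[\U(V)]}\varphi_1(x)\varphi_2(x)\theta_\phi(x)\rd x\ne0.
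\]
\end{enumerate}
In particular, $L(\half,\mu)\ne0$ if and only if $\int_{[\U(V)]}\theta_\phi\ne0$ for some skew-Hermitian line $V$ and some $\phi$.
\end{theorem}

Let $v$ be a place that does not split in $E$. Call a triple $(V_v,\pi_{1,v},\pi_{2,v})$ distinguished if $\pi_{1,v}\otimes\pi_{2,v}\otimes\omega_v$ has a nonzero (continuous) $\U(V_v)$-invariant linear form. We need the uniqueness part of the local Gan--Gross--Prasad conjecture, proved by Gan--Ichino~\cite{GI} at finite places and by Xue~\cite{Xue} at real places.

\begin{theorem}\label{thm:local_GGP}
Fix two tempered $L$-parameters for unitary groups of rank $n$ over $F_v$. Up to isomorphism there is exactly one distinguished triple in which $\pi_{1,v}$ has the first parameter and $\pi_{2,v}$ has the second.
\end{theorem}

\section{The trace formula}

\subsection{The two expansions}

In this section $V$ is definite, so $[G]$ is compact. A test function is an $f\in C_c^\infty(G(\bA))$ that is $G(F_\infty)$-finite on both sides. The operator $R(f)$ on $L^2([G])$ has finite rank, and its kernel is $k_f(x,y)=\sum_{\gamma\in G(F)}f(x^{-1}\gamma y)$. Fix an orthogonal decomposition of $L^2([G])$ into irreducible representations $\pi$. The two expressions for the kernel give
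\begin{equation}\label{eq:TF}
J(f,\phi):=\int_{[G]}k_f(x,x)\theta_\phi(x)\rd x=\sum_\pi J_\pi(f,\phi)=\sum_\gamma J_\gamma(f,\phi).
\end{equation}
Here $\gamma$ runs over the conjugacy classes of $G(F)$, and both sums are finite. The terms are
\begin{align*}
J_\pi(f,\phi)&=\sum_{\varphi}\int_{[G]}(\pi(f)\varphi)(x)\,\overline{\varphi(x)}\,\theta_\phi(x)\rd x,\\
J_\gamma(f,\phi)&=\int_{G_\gamma(\bA)\bs G(\bA)}f(x^{-1}\gamma x)\,\cP_{G_\gamma}(\omega(x)\phi)\rd x,
\end{align*}
where $\varphi$ runs over an orthonormal basis of $\pi$, the group $G_\gamma$ is the centralizer of $\gamma$, and $\cP_H(\phi)=\int_{[H]}\theta_\phi(h)\rd h$.

The adjoint involution of $V$ preserves the algebra $E[\gamma]$, and it is positive because $V$ is definite. Hence $E[\gamma]=\prod_iE_i$, where $E_i=F_iE$ for totally real extensions $F_i/F$. Accordingly $V$ is an orthogonal sum $\bigoplus_iV_i$. The form on $V_i$ is the trace of a skew-Hermitian form over $E_i$, and
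\[
G_\gamma=\prod_i\Res_{F_i/F}\U(V_i).
\]
The element $\gamma$ is regular if and only if every $V_i$ is a line over $E_i$.

\subsection{Singular terms}

\begin{lemma}\label{lemma:singular}
If $\gamma$ is not regular, then $\cP_{G_\gamma}=0$.
\end{lemma}

\begin{proof}
Choose a finite place $v$ that splits completely in every $E_i$. In a suitable basis, $G_\gamma(F_v)$ contains a group $\GL_m(F_v)$ with $m\ge2$, acting on the first $m$ coordinates. If $\cP_{G_\gamma}\ne0$, then by~\eqref{eq:split_model} there is a nonzero distribution $D$ on $F_v^m$ such that
\[
D(\Phi(\,\cdot\,g))=\mu_w(\det g)^{-1}|\det g|^{-1/2}D(\Phi).
\]
It is invariant under $\SL_m(F_v)$, which is transitive on nonzero vectors. So $D$ is a combination of the delta function at $0$ and the Haar measure. These transform by $1$ and $|\det|^{-1}$ respectively. As $\mu_w$ is unitary, $D=0$, a contradiction.
\end{proof}

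\subsection{Regular terms}

The compatibility in the next lemma is known, cf.~\cite{BFG}. We include a short proof.

\begin{lemma}\label{lemma:regular}
Let $\gamma$ be regular and $T=G_\gamma$. Let $\omega_i$ be the Weil representation of $\U(V_i)$ attached to $(\psi\circ\Tr_{F_i/F},\,\mu\circ N_{E_i/E})$. Then $\omega|_{T(\bA)}\simeq\bigotimes_i\omega_i$, compatibly with theta functions. In particular, if $\cP_T\ne0$ then $L(\half,\mu\circ N_{E_i/E})\ne0$ for all $i$.
\end{lemma}

\begin{proof}
The symplectic spaces over $F$ underlying $V$ and $\bigoplus_iV_i$ are the same. Hence $\omega$ and $\bigotimes_i\omega_i$ are realized on the same representation of the Heisenberg group, with the same theta distribution. By Schur's lemma the two actions of $T(\bA)$ differ by a character $\chi$. Under either action $T(F)$ fixes the theta distribution, so $\chi$ is automorphic.

By~\eqref{eq:split_model}, $\chi$ is trivial on $T(F_v)$ for every finite $v$ split in $E$. Thus the Hecke character $a\mapsto\chi(a/a^{\mathsf c})$ of $E_i$ is trivial at a set of places of density one, and hence is trivial. Hilbert's Theorem~90 gives $\chi=1$. The last assertion follows from Theorem~\ref{thm:GGP} for the extension $E_i/F_i$.
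\end{proof}

\part{Central values}

From now on $n\ge2$.

\section{Local orbital integrals}

\subsection{The split case}\label{subsec:split}

Let $v$ be a finite place split in $E$, and let $w\mid v$ with $\mu_w$ unramified. Let $\cO$ be the ring of integers of $E_w$, $\varpi$ a uniformizer, and $q$ the order of the residue field. Put
\[
z_w=\mu_w(\varpi)q^{-1/2}.
\]
In this subsection $G=\GL_n(E_w)$ and $T$ is the diagonal torus. The groups $\GL_n(\cO)$ and $T(\cO)$ have volume one.

Let $u_0=(1,\dots,1)$. By Tate's local theory, the $T$-invariant linear forms on $\omega_v$ are the multiples of the absolutely convergent integral
\[
\cL(\Phi)=\int_T\omega_v(t)\Phi(u_0)\rd t.
\]
Let $\Phi_0$ be the characteristic function of $\cO^n$. Then $\cL(\Phi_0)=(1-z_w)^{-n}\ne0$.

Let $f_v$ be the character of an irreducible cuspidal representation of $\GL_n(\cO/\varpi)$, inflated to $\GL_n(\cO)$ and extended by zero. An irreducible representation $\pi_v$ with $\pi_v(f_v)\ne0$ is supercuspidal. By Green's formula~\cite{Gre}, the value of $f_v$ on an element whose reduction is unipotent with $r$ Jordan blocks is
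\begin{equation}\label{eq:green}
(-1)^{n-1}\prod_{i=1}^{r-1}(1-q^i).
\end{equation}
For regular $\gamma\in T$ put
\[
O_v(\gamma)=\int_{T\bs G}f_v(x^{-1}\gamma x)\,\cL(\omega_v(x)\Phi_0)\rd x.
\]

\begin{prop}\label{prop:congruence}
Let $\gamma=(\gamma_1,\dots,\gamma_n)\in T$ satisfy
\begin{equation}\label{eq:cluster}
\gamma_i\equiv1\pmod\varpi,\qquad\ord(\gamma_i-\gamma_j)=1\quad(i\ne j).
\end{equation}
There is a polynomial $Q\in\Z[X]$ such that
\[
O_v(\gamma)=(-1)^{n-1}z_w^{-n(n-1)/2}\,\frac{Q(z_w)}{(1-z_w)^n},\qquad
Q(X)\equiv(1-X)^n(1-X^n)^{n-2}\pmod{q-1}.
\]
\end{prop}

\begin{proof}
We first write the integral as a sum over lattices. By~\eqref{eq:split_model},
\[
O_v(\gamma)=\int_Gf_v(x^{-1}\gamma x)\,\Phi_0(u_0x)\,z_w^{\ord\det x}\rd x.
\]
View $E_w^n$ as an algebra with unit $u_0$, and put $R=\cO[\gamma]$. This is a local ring with maximal ideal $\mathfrak m=(\varpi,\gamma-1)$. The Vandermonde determinant gives $\len(\cO^n/R)=n(n-1)/2$.

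To a coset $x\GL_n(\cO)$ attach the lattice $M=\cO^nx^{-1}$. The integrand vanishes unless $M\gamma=M$ and $u_0\in M$, that is, unless $M$ is an $R$-module containing $R$. In that case $\gamma$ is unipotent on $M/\varpi M$, with $r(M)=\dim M/\mathfrak mM$ Jordan blocks. By~\eqref{eq:green} we get $O_v(\gamma)=(-1)^{n-1}z_w^{-n(n-1)/2}Z(z_w)$, where
\[
Z(X)=\sum_{M\supset R}X^{\len(M/R)}\prod_{i=1}^{r(M)-1}(1-q^i)\in\Z[[X]].
\]
The $R$-stable lattices form finitely many $T$-orbits, since each orbit has a member lying between $\cO^n$ and the conductor of $R$. Each orbit contributes to $Z$ a Tate integral on $E_w^n$. It converges absolutely for $|X|<1$ and lies in $(1-X)^{-n}\Q[X,X^{-1}]$. Hence $Q=(1-X)^nZ$ lies in $\Z[X]$. It remains to prove
\begin{equation}\label{eq:Z_mod}
Z(X)\equiv(1-X^n)^{n-2}\pmod{q-1}.
\end{equation}

The terms with $r(M)\ge2$ are divisible by $q-1$. By Nakayama's lemma, the remaining lattices are the $M=b^{-1}R$, where $b$ runs over the non-zero-divisors of $R$ modulo $R^\times$. For such $M$ we have $\len(M/R)=\sum_i\ord b_i$. For $\nu\in\Z_{\ge0}^n$ put
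\[
|\nu|=\sum_i\nu_i,\qquad R_\nu=\{b\in R\mid\ord b_i\ge\nu_i\text{ for all }i\},\qquad h(\nu)=\len(R/R_\nu).
\]
Let $N(\nu)$ be the number of classes $bR^\times$ with $\ord b_i=\nu_i$ for all $i$. If $R$ has volume one, each such class has volume $q^{-|\nu|}(1-q^{-1})$. Write $e_I$ for the indicator vector of $I\subset\{1,\dots,n\}$. Inclusion and exclusion give
\begin{equation}\label{eq:N_nu}
N(\nu)=q^{|\nu|}\sum_I(-1)^{|I|}\,\frac{q^{-h(\nu+e_I)}-1}{1-q^{-1}}\equiv-\sum_I(-1)^{|I|}h(\nu+e_I)\pmod{q-1}.
\end{equation}

To compute $h(\nu)$, reorder the coordinates so that $\nu_1\ge\dots\ge\nu_n$. The elements $b^{(j)}=\prod_{i<j}(\gamma-\gamma_i)$, $1\le j\le n$, form an $\cO$-basis of $R$. The $i$-th coordinate of $b^{(j)}$ is zero for $i<j$, and has valuation $j-1$ for $i\ge j$. Looking at the coordinates one after another, we see that $\sum_ja_jb^{(j)}$ lies in $R_\nu$ if and only if $\ord a_j+j-1\ge\nu_j$ for all $j$. Therefore
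\[
h(\nu)=\sum_j\max(\nu_j-j+1,0)=\sum_{d\ge0}\min\bigl(d+1,\#\{i\mid\nu_i>d\}\bigr).
\]
The last expression does not depend on the ordering.

Substitute it in~\eqref{eq:N_nu}. If $\nu_i\ne d$ for some $i$, then the $d$-th summand of $h(\nu+e_I)$ does not depend on whether $i\in I$, so its alternating sum is zero. Thus $N(\nu)\equiv0$ unless $\nu=(d,\dots,d)$ for some $d$. In that case
\[
N(\nu)\equiv-\sum_{m=0}^n(-1)^m\binom nm\min(d+1,m)=\sum_{j=0}^d(-1)^j\binom{n-1}j=(-1)^d\binom{n-2}d.
\]
Multiplying by $X^{nd}$ and summing over $d$ gives~\eqref{eq:Z_mod}.
\end{proof}

\begin{remark}
The ring $R$ is an arithmetic analogue of $n$ lines through a point of the plane. The count of principal ideals modulo $q-1$ imitates the formula of Campillo, Delgado and Gusein-Zade~\cite{CDG} for the Alexander polynomial of a plane curve singularity.
\end{remark}

\begin{coro}\label{coro:split}
There are infinitely many split places $v$, with $w\mid v$ as above, such that $q>n$ and $O_v(\gamma)\ne0$ for every $\gamma$ satisfying~\eqref{eq:cluster}.
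\end{coro}

\begin{proof}
For $\beta\in E^\times$ put
\[
\xi(\beta)=\prod_{u\mid\infty}\sigma_u(\beta)^{-k_u-1}\sigma_u(\beta^{\mathsf c})^{k_u}\in\overline\Q^\times.
\]
On $E^1$ this equals $\prod_u\sigma_u(\beta)^{-2k_u-1}$. By weak approximation there is a $\beta_0\in E^1$ with $\xi(\beta_0)^n\ne1$. Let $\mathfrak f$ be the conductor of $\mu$. Choose a prime $\ell>n$, prime to $\mathfrak f$, such that $\beta_0$ and $\xi(\beta_0)^n-1$ are units at all primes above $\ell$.

By Dirichlet's theorem for ray classes, $E$ has infinitely many primes $w=(\beta)$, unramified and of degree one over $\Q$, with $\beta\equiv1\pmod{\mathfrak f}$ and $\beta\equiv\beta_0\pmod\ell$. Such a $w$ is split over $F$, and $q=N_{E/\Q}\beta\equiv1\pmod\ell$. Since $\mu(\beta)=1$, we have
\[
z_w=\mu_\infty(\beta)^{-1}q^{-1/2}=\xi(\beta)\equiv\xi(\beta_0)
\]
modulo every prime above $\ell$. Hence $(1-z_w)^n(1-z_w^n)^{n-2}$ is a unit at these primes. By Proposition~\ref{prop:congruence}, so is $Q(z_w)$.
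\end{proof}

\subsection{The Archimedean case}

Let $v$ be real, let $G$ be the compact group $\U(n)$ with volume one, and let $T$ be its diagonal torus. Assume that $\omega_v$ is the second representation in~\eqref{eq:fock}. Its $T$-fixed vectors form a line. This line is spanned by a unit vector $e_v$ in the irreducible summand
\[
W=\Sym^{nk_v}(\C^n)^\vee\otimes{\det}^{k_v}.
\]

\begin{lemma}\label{lemma:arch}
Assume that $\lambda_{v,i}-\lambda_{v,i+1}\ge k_v$ for all $i$. There are a $G$-finite function $f_v$ on $G$ and a nonzero Laurent polynomial $a_v$ on $T$ with the following properties.
\begin{enumerate}
\item If $\pi_v$ is irreducible and $\pi_v(f_v)\ne0$, then $\pi_v$ has highest weight $\lambda_v$.
\item For $\gamma\in T$ we have
\[
O_v(\gamma):=\int_Gf_v(x^{-1}\gamma x)\langle\omega_v(x)e_v,e_v\rangle\rd x=\frac{a_v(\gamma)}{\dim W}.
\]
\item If $k_v=0$, then $a_v$ is a nonzero multiple of an irreducible character.
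\end{enumerate}
\end{lemma}

\begin{proof}
Let $\rho$ be the dual of the representation with highest weight $\lambda_v$. By Pieri's rule, the hypothesis says that $\rho^\vee\otimes\Sym^{nk_v}(\C^n)$ contains $\rho^\vee\otimes\det^{k_v}$. So there is a nonzero map $\pr:\End(\rho)\to W$ that is equivariant for conjugation. Put $f_v(g)=\langle\pr\rho(g),e_v\rangle$. This is a sum of matrix coefficients of $\rho$, which gives (1).

For $\gamma\in T$ the vector $\pr\rho(\gamma)$ is fixed by $T$, so it equals $a_v(\gamma)e_v$ for a Laurent polynomial $a_v$. The conjugates of the operators $\rho(\gamma)$ span $\End(\rho)$, so $a_v\ne0$. We have
\[
f_v(x^{-1}\gamma x)=a_v(\gamma)\overline{\langle\omega_v(x)e_v,e_v\rangle},
\]
and (2) follows from Schur orthogonality. If $k_v=0$, then $\pr$ is a multiple of the trace, which gives (3).
\end{proof}

\section{Non-vanishing}

In this section we assume that $L(\half,\mu)\ne0$, and we fix a weight $\lambda$ with $\lambda_{v,i}-\lambda_{v,i+1}\ge k_v$ for all $v$ and $i$.

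\subsection{Setup}

By Theorem~\ref{thm:GGP} there is a skew-Hermitian line $V_1$ with $\cP_{\U(V_1)}\ne0$. Put
\[
V=V_1^{\oplus n},\qquad G=\U(V),\qquad T=\U(V_1)^n.
\]
Then $V$ is definite, and $\cP_T\ne0$ by Lemma~\ref{lemma:regular}. At a real place $\omega_v$ therefore has a $T(F_v)$-fixed vector, so it is the second representation in~\eqref{eq:fock}. We make the following choices.

\begin{itemize}
\item A vector $\phi=\bigotimes_v\phi_v$ with $\cP_T(\phi)\ne0$. After averaging over $T(F_\infty)$, we may assume that $\phi_v=e_v$ for $v\mid\infty$.

\item A lattice $\Lambda\subset V_1$, and for each finite $v$ a compact open subgroup $K_v\subset G(F_v)$ fixing $\phi_v$. For almost all $v$ it is the stabilizer of $\Lambda_v^n$.

\item A place $v_0\nmid p$ as in Corollary~\ref{coro:split}, at which $\phi_{v_0}=\Phi_0$ and $K_{v_0}=\GL_n(\cO)$. There are infinitely many such places.

\item Another finite split place $v_1$, and a place $w_1\mid v_1$.
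\end{itemize}

\subsection{A family of regular elements}

The Cayley transform $\fc(x)=(x+\tau)/(x-\tau)$ maps $F$ bijectively onto $E^1\setminus\{1\}$. By weak approximation there are distinct $x_1,\dots,x_n\in F$ such that $\gamma=(\fc(x_1),\dots,\fc(x_n))\in T(F)$ has the following three properties.
\begin{enumerate}
\item[(a)] It satisfies~\eqref{eq:cluster} at $v_0$.
\item[(b)] Its coordinates have distinct valuations at $w_1$.
\item[(c)] $a_v(\gamma)\ne0$ for all $v\mid\infty$.
\end{enumerate}

If all $k_v=0$, then (b) implies (c) for every $\lambda$. Indeed, an irreducible character is a Laurent polynomial with integer coefficients. When it is evaluated at $\gamma$, exactly one monomial has the smallest valuation at $w_1$. This monomial is an extreme weight, so its coefficient is $1$, and the value is a nonzero element of $E$. In this case we choose the $x_i$ using only (a) and (b), and so independently of $\lambda$.

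For $t\in\cO_F$ put
\[
\gamma(t)=(\fc(x_1+t),\dots,\fc(x_n+t))\in T(F).
\]
Fix a finite set $S$ of finite places that contains $v_0$, $v_1$ and the places above $p$. We take it so large that the following hold for every finite $v\notin S$.
\begin{itemize}
\item $E/F$ is unramified at $v$, the lattice $\Lambda_v$ is self-dual, and $K_v$ is the stabilizer of $\Lambda_v^n$.
\item The $x_i$ are integral at $v$. The elements $2\tau$, $x_i-x_j$ ($i\ne j$) and $x_i-x_1-2\tau$ are units above $v$.
\end{itemize}
The same set $S$ works for the whole family, in the following sense.

\begin{lemma}\label{lemma:unramified}
Let $t\in\cO_F$ and $\gamma=\gamma(t)$, and let $v\notin S$ be finite. Every $g\in K_v\gamma K_v$ with the same characteristic polynomial as $\gamma$ is conjugate to $\gamma$ under $K_v$.
\end{lemma}

\begin{proof}
Put $y_i=x_i+t$, so that
\begin{equation}\label{eq:difference}
\gamma_i-\gamma_j=\frac{2\tau(x_j-x_i)}{(y_i-\tau)(y_j-\tau)}.
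\end{equation}

Suppose that $v$ is inert. Then the $y_i\pm\tau$ are units, so $g\in K_v$, and the $\gamma_i$ are distinct modulo $v$. Hence $\Lambda_v^n$ is the direct sum of its intersections with the eigenlines of $g$. These summands are orthogonal to each other, and therefore self-dual. All self-dual lattices of rank one are isometric, since $E_v/F_v$ is unramified. The assertion follows.

Suppose that $v$ is split, so that $K_v=\GL_n(\cO)$. At most one of the elements $y_i+\tau$ is a non-unit, and the same holds for the $y_i-\tau$. These cannot occur for the same index. Thus there are integers $a,b\ge0$ such that the valuations of the $\gamma_i$ are $a,-b,0,\dots,0$ in some order. By~\eqref{eq:difference}, those $\gamma_i$ that are units are distinct modulo $\varpi$.

If $b>0$, then $\varpi^bg$ is an integral matrix with exactly one unit eigenvalue. By Hensel's lemma, the projector onto the corresponding eigenline preserves $\cO^n$. If $a>0$, the same argument applies to $\varpi^ag^{-1}$. After splitting off these lines, we are left with a summand of $\cO^n$ on which all elementary divisors of $g$ are units. There $g$ is an automorphism whose eigenvalues are distinct modulo $\varpi$. So $\cO^n$ has a basis of eigenvectors of $g$.
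\end{proof}

We now choose $t$. By Hermite's theorem there are only finitely many extensions $E'/E$, unramified outside $S$, with $1<[E':E]\le n$. A transitive permutation group on more than one point contains an element without fixed points. So by Chebotarev's theorem we can attach to each $E'$ a finite place $w(E')$ of $E$ above which $E'$ has no place of residue degree one. We may assume that these places lie over distinct split places of $F$ outside $S$.

By the Chinese remainder theorem there are infinitely many $t\in\cO_F$ such that $\gamma(t)$ satisfies (a) and (b), and $x_1+t+\tau$ has valuation $1$ at every $w(E')$. Each $a_v(\gamma(t))$ is a rational function of $\sigma_v(t)$ that is nonzero at $0$. So (c) excludes only finitely many $t$. We fix one of the others, and from now on write $\gamma=\gamma(t)$. If all $k_v=0$, this choice does not depend on $\lambda$. The conditions on $S$ give
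\begin{equation}\label{eq:minuscule}
(\ord\gamma_1,\dots,\ord\gamma_n)=(1,0,\dots,0)\quad\text{at every }w(E').
\end{equation}

\subsection{Isolation of one conjugacy class}

Define $f=\bigotimes_vf_v$ as follows. At the real places use Lemma~\ref{lemma:arch}, and at $v_0$ use the function of Subsection~\ref{subsec:split}. At any other place let $f_v$ be the characteristic function of the following compact open set $U_v$.
\begin{itemize}
\item If $v\notin S$, then $U_v=K_v\gamma K_v$.
\item If $v\in S\setminus\{v_0\}$, choose a compact open neighbourhood $N_v$ of $\gamma$ in $T(F_v)$ whose elements are regular and have pairwise distinct characteristic polynomials. Let $U_v$ be the set of $K_v$-conjugates of elements of $N_v$. It is open, because conjugation $G\times T^{\mathrm{reg}}\to G$ is submersive.
\end{itemize}
In both cases $U_v$ has the following property, by Lemma~\ref{lemma:unramified} or by construction:
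\begin{equation}\label{eq:star}
\text{an element of $U_v$ with the characteristic polynomial of $\gamma$ is $K_v$-conjugate to $\gamma$.}
\end{equation}

\begin{prop}\label{prop:isolation}
If $N_{v_1}$ is small enough, then $J(f,\phi)\ne0$. How small it has to be depends on $\gamma$ and on the sets $K_v$ and $U_v$, but not otherwise on $\lambda$.
\end{prop}

\begin{proof}
The support of $f$ lies in the compact set $G(F_\infty)\times K_{v_0}\times\prod_vU_v$. Consider the elements $\delta\in G(F)$ that have a $G(\bA)$-conjugate in this set. Since $E$ is discrete in $\bA_E$, they have only finitely many characteristic polynomials. After shrinking $N_{v_1}$, only that of $\gamma$ remains.

Such a $\delta$ is conjugate to $\gamma$ in $G(F_v)$ for every $v$. This is clear at the real places and at $v_0$, and follows from~\eqref{eq:star} elsewhere. So each eigenline of $\delta$ is everywhere locally isometric to $V_1$. By the Hasse norm theorem it is isometric to $V_1$. The eigenlines are mutually orthogonal, so $\delta$ is conjugate to $\gamma$ in $G(F)$. By~\eqref{eq:TF},
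\[
J(f,\phi)=\int_{T(\bA)\bs G(\bA)}f(x^{-1}\gamma x)\,\cP_T(\omega(x)\phi)\rd x.
\]

Let $v\ne v_0$ be finite. By~\eqref{eq:star}, the function $x_v\mapsto f_v(x_v^{-1}\gamma x_v)$ is the characteristic function of $T(F_v)K_v$. On this set $x_v$ does not affect $\cP_T(\omega(x)\phi)$. At $v_0$ and at the real places, the $T(F_v)$-invariant linear forms on $\omega_v$ are the multiples of $\cL$ and of $\langle\,\cdot\,,e_v\rangle$ respectively. Hence there is a constant $C>0$ such that
\[
J(f,\phi)=C\,\cP_T(\phi)\,\frac{O_{v_0}(\gamma)}{\cL(\Phi_0)}\prod_{v\mid\infty}O_v(\gamma).
\]
This is nonzero by (a) and Corollary~\ref{coro:split}, and by (c) and Lemma~\ref{lemma:arch}.
\end{proof}

\subsection{The non-vanishing theorem}

\begin{theorem}\label{thm:nonvanishing}
Let $n\ge2$ and assume that $L(\half,\mu)\ne0$.
\begin{enumerate}
\item Let $\lambda$ be a weight with $\lambda_{v,i}-\lambda_{v,i+1}\ge k_v$ for all $v$ and $i$. There are infinitely many $\Pi\in\cA(\lambda)$, no two of them twists of each other by a character, such that
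\[
L(\half,\Pi,\Ad\otimes\mu)\ne0,
\]
and such that $r_\Pi$ is irreducible and is not induced from a proper open subgroup.

\item Suppose that $k_v=0$ for all $v$. There are a definite unitary group $G$ and a compact open subgroup $K\subset G(\bA_f)$ with the following property. For every weight $\lambda$, some $\Pi$ as in (1) is the base change of an automorphic representation of $G(\bA)$ with a nonzero $K$-fixed vector.
\end{enumerate}
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:isolation} and~\eqref{eq:TF}, there is a $\pi$ with $J_\pi(f,\phi)\ne0$. In particular $\pi(f)\ne0$. Hence $\pi_v$ has highest weight $\lambda_v$ at the real places, is supercuspidal at $v_0$, and is unramified at the finite places outside $S$. By Subsection~\ref{subsec:BC}, its base change $\Pi$ lies in $\cA(\lambda)$, and $r_\Pi$ is irreducible and unramified outside $S$.

The base change of $\overline\pi$ is $\Pi^\vee$, and the Fourier--Jacobi period is nonzero on $\pi\otimes\overline\pi$. Theorem~\ref{thm:GGP} gives $L(\half,\Pi\times\Pi^\vee\otimes\mu)\ne0$. Dividing by $L(\half,\mu)$, we get $L(\half,\Pi,\Ad\otimes\mu)\ne0$.

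Suppose that $r_\Pi$ is induced from an extension $E'\ne E$. Then $[E':E]\le n$ and $E'/E$ is unramified outside $S$. Put $w=w(E')$. Since $E'$ has no place of residue degree one above $w$, the trace of Frobenius at $w$ on $r_\Pi$ is zero. So the Satake parameter of $\Pi_w$ has trace zero. Let $v$ be the place below $w$. By~\eqref{eq:minuscule}, $\pi_v(f_v)$ acts on the spherical vector by a multiple of this trace. This contradicts $\pi(f)\ne0$.

The set of places at which a given $\Pi$ is supercuspidal is finite, and it is unchanged by twisting. Since there are infinitely many choices for $v_0$, we obtain infinitely many classes up to twist. This proves (1).

If all $k_v=0$, then $G$ and the finite components of $f$ do not depend on $\lambda$. Any compact open subgroup $K$ under which $f$ is bi-invariant then satisfies (2).
\end{proof}

\section{Holomorphy}

In this section $A$ is an elliptic curve over $F$ that has complex multiplication, over $\overline F$, by an order in an imaginary quadratic field $\cK$. We take $E=F\cK$, and we let $\mu$ be the unitary Hecke character of $A$. Then $\mu|_{\bA^\times}=\eta$ and all $k_v=0$. Both $E/F$ and $\mu$ are unramified at the places of good reduction. For every totally real extension $F'/F$, the function $L(A/F',s+\half)$ is the finite part of $L(s,\mu\circ N_{F'E/E})$.

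We assume that one of the following holds.
\begin{enumerate}
\item[(H1)] The group $A(F)$ is infinite.
\item[(H2)] The curve $A$ is defined over $\Q$, and $L(A/\Q,1)=0$.
\end{enumerate}

\subsection{The geometric side}

We use two results towards the Birch and Swinnerton-Dyer conjecture.

\begin{itemize}
\item Let $F'$ be totally real, and let $B$ be a CM elliptic curve over $F'$ with $L(B/F',1)\ne0$. Then $B(F')$ is finite, and the $\ell$-primary part of the Tate--Shafarevich group of $B/F'$ is finite for infinitely many primes $\ell$. This is due to Nekov\'a\v r~\cite[Introduction]{Nek}.

\item Let $B$ be an elliptic curve over $\cK$ with complex multiplication by $\cO_\cK$, and let $\ell\ge5$ be a prime. If $L(B/\cK,1)=0$, then $\Sel_{\ell^\infty}(B/\cK)$ is infinite. This is due to Rubin~\cite[Theorem~11.1]{Rub}.
\end{itemize}

\begin{prop}\label{prop:J_zero}
For every definite $V$, every test function $f$ and every $\phi$, we have $J(f,\phi)=0$.
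\end{prop}

\begin{proof}
By Lemmas~\ref{lemma:singular} and~\ref{lemma:regular}, it suffices to show that $L(A/F',1)=0$ for every totally real extension $F'/F$. Suppose that $L(A/F',1)\ne0$. Then $A(F')$ is finite, which contradicts (H1).

Assume (H2) instead. Nekov\'a\v r's theorem gives a prime $\ell\nmid6[F':\Q]$ for which $\Sel_{\ell^\infty}(A/F')$ is finite. The group $\Sel_{\ell^\infty}(A/\Q)$ injects into it, and so is finite. Now $A$ is isogenous over $\Q$ to its quadratic twist by $\cK$, so $\Sel_{\ell^\infty}(A/\cK)$ is finite too. On the other hand $L(A/\cK,1)=L(A/\Q,1)^2=0$. This contradicts Rubin's theorem, applied to an isogenous curve with multiplication by $\cO_\cK$.
\end{proof}

\subsection{The spectral side}

The formula~\eqref{eq:TF} sees only definite spaces, and only pairs of the form $(\pi,\overline\pi)$. We check that Theorem~\ref{thm:GGP} produces such a pair.

\begin{prop}\label{prop:diagonal}
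Let $\Pi\in\cA(\lambda)$. Assume that $\Pi_v$ is unramified or square integrable at every non-split place $v$ where $A$ has bad reduction. Let $(V,\pi_1,\pi_2)$ be as in Theorem~\ref{thm:GGP}(2) for the pair $(\Pi,\Pi^\vee)$. Then $V$ is definite and $\pi_2=\overline{\pi_1}$.
\end{prop}

\begin{proof}
Both $\pi_1$ and $\overline{\pi_2}$ have base change $\Pi$, so their components at $v$ lie in the same $L$-packet. By multiplicity one, it suffices to prove that $V$ is definite and that $\pi_{1,v}\simeq\overline{\pi_{2,v}}$ for all $v$. This holds at split places, where the packet is a singleton. At any other place the triple $(V_v,\pi_{1,v},\pi_{2,v})$ is distinguished. There are four cases.

Suppose that $v$ is real. Since $k_v=0$, the second representation in~\eqref{eq:fock} contains the trivial representation. The corresponding definite space, the representation of highest weight $\lambda_v$, and its dual therefore form a distinguished triple. By Theorem~\ref{thm:local_GGP}, this triple is $(V_v,\pi_{1,v},\pi_{2,v})$.

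Suppose that $v$ is finite and $A$ has good reduction at $v$. Then $E_v/F_v$ is unramified, $\mu_v$ is the unramified quadratic character, and $-1$ is a norm. Hence $\overline{\omega_v}\simeq\omega_v$. So $(V_v,\overline{\pi_{2,v}},\overline{\pi_{1,v}})$ is also distinguished. It has the same pair of parameters, and Theorem~\ref{thm:local_GGP} gives the assertion.

Suppose that $v$ is finite and $\Pi_v$ is square integrable. Its parameter is irreducible, so its packet on $\U(V_v)$ is a singleton.

Suppose finally that $v$ is finite and $\Pi_v$ is unramified. Then $\Pi_v^\vee\simeq\Pi_v^{\mathsf c}\simeq\Pi_v$. Applying Theorem~\ref{thm:local_GGP} to $(V_v,\pi_{2,v},\pi_{1,v})$ gives $\pi_{1,v}\simeq\pi_{2,v}$. It remains to see that $\pi_{1,v}\simeq\overline{\pi_{1,v}}$.

The only conjugate self-dual characters that can occur in the parameter are the trivial character and the unramified quadratic character. The first is conjugate orthogonal. The second is conjugate symplectic if $v$ is inert, and conjugate orthogonal if $v$ is ramified. If $n$ is odd, the component group therefore has order at most $4$, and the centre has nontrivial image in it. If $n$ is even, it has order at most $2$, the centre has trivial image in it, and it is trivial unless $v$ is inert.

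So the packet on $\U(V_v)$ has at most two members. If it has two, then $\U(V_v)$ is quasi-split, and $n$ is odd or $-1$ is a norm. In either case a Whittaker datum is conjugate to its inverse. Exactly one of the two members is generic for this datum, and $\pi_{1,v}$ is generic if and only if $\overline{\pi_{1,v}}$ is. Hence they are isomorphic.
\end{proof}

\subsection{The vanishing theorem}

\begin{theorem}\label{thm:vanishing}
Let $A$ be a CM elliptic curve over $F$ satisfying (H1) or (H2), with Hecke character $\mu$. Let $n\ge2$, let $\lambda$ be any weight, and let $\Pi\in\cA(\lambda)$. Assume that $\Pi_v$ is unramified or square integrable at every non-split place $v$ where $A$ has bad reduction. Then
\[
L(\half,\Pi\times\Pi^\vee\otimes\mu)=0.
\]
\end{theorem}

\begin{proof}
Suppose not. By Theorem~\ref{thm:GGP} and Proposition~\ref{prop:diagonal}, there are a definite $V$, a representation $\pi$ of $G=\U(V)$ with base change $\Pi$, and vectors $\varphi_1,\varphi_2\in\pi$ and $\phi\in\omega$, such that
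\[
\int_{[G]}\varphi_1(x)\overline{\varphi_2(x)}\theta_\phi(x)\rd x\ne0.
\]
Let $K\subset G(\bA_f)$ be a compact open subgroup fixing $\varphi_1$ and $\varphi_2$. The $K$-fixed vectors in the $\pi_\infty$-isotypic part of $L^2([G])$ form a finite-dimensional space. It is a semisimple module over the corresponding Hecke algebra, and the simple module $\pi^K$ occurs in it once. By the Jacobson density theorem there is a test function $f$ such that $R(f)$ is the rank one operator $\varphi\mapsto\langle\varphi,\varphi_2\rangle\varphi_1$. Then $J(f,\phi)$ equals the integral above. This contradicts Proposition~\ref{prop:J_zero}.
\end{proof}

\begin{coro}\label{coro:holomorphy}
Let $F=\Q$, and let $A$ be a CM elliptic curve over $\Q$ of analytic rank at most one. For every $n\ge2$ and every $\Pi$ as in Theorem~\ref{thm:vanishing}, the function $L(s,\Pi,\Ad\otimes\mu)$ is holomorphic at $s=\half$.
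\end{coro}

\begin{proof}
The Rankin--Selberg $L$-function is holomorphic at $\half$, so there is nothing to prove if $L(\half,\mu)\ne0$. Otherwise (H2) holds and the zero of $L(s,\mu)$ is simple. By Theorem~\ref{thm:vanishing}, it is cancelled by a zero of the numerator.
\end{proof}

\begin{remark}
Theorem~\ref{thm:vanishing} is not a consequence of the functional equation. Take $F=\Q$, and suppose that $\Pi$ is unramified at all finite places. At a finite place the root number of $\Pi\times\Pi^\vee\otimes\mu$ is the $n^2$-th power of that of $\mu$. At infinity it is $i^n$, while that of $\mu$ is $i$. So the global sign is $\epsilon(A)^n(-1)^{n(n-1)/2}$, where $\epsilon(A)$ is the root number of $A$. If $\epsilon(A)=-1$ and $n\equiv0,3\pmod4$, this sign is $+1$. The theorem then gives a central zero of order at least two.
\end{remark}

\end{document}
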